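\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dw}{\partial_\omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\re}{\operatorname{Re}}

\title[Non-resistive MHD with any frequency vector]
{Stability and instability of constant magnetic fields on the torus, with viscosity, no resistivity and any frequency vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the incompressible magnetohydrodynamic equations on $\T^d$, with viscosity and without resistivity, near a constant magnetic field $\omega\neq0$. Stability is known when $\omega$ is Diophantine. We determine when this condition is needed. For $d=2$ it is never needed: every $\omega$ is nonlinearly stable, without symmetry assumptions, and the admissible size of the perturbation does not depend on the direction of $\omega$. For $d\ge3$ the field is stable if and only if it is Diophantine. If it is not, perturbations which are arbitrarily small in any given Sobolev norm produce arbitrarily large currents. Nevertheless, in all dimensions and for all $\omega$, we obtain global solutions and relaxation to equilibrium for the small perturbations which deform the field lines without changing their topology. In the proof, we write the equations as a system of damped oscillators, and we estimate these uniformly in the real variable that replaces the small divisors.
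\end{abstract}

\maketitle

\section{Introduction}

A viscous, incompressible and perfectly conducting fluid in a periodic box is described by
\begin{equation}\label{mhd}
\begin{aligned}
&u_t+u\cdot\nabla u-\nu\Delta u+\nabla p=B\cdot\nabla B,\\
&B_t+u\cdot\nabla B=B\cdot\nabla u,\qquad \dv u=\dv B=0,
\end{aligned}
\qquad x\in\T^d=(\R/2\pi\Z)^d .
\end{equation}
Here $d\ge2$, $\nu>0$, $u$ is the velocity and $B$ is the magnetic field. For each $\omega\in\R^d\setminus\{0\}$, the pair $(u,B)=(0,\omega)$ is an equilibrium. Its field lines are the orbits of the linear flow with frequency vector $\omega$.

Only the velocity is dissipated in \eqref{mhd}. The magnetic field is damped indirectly, because bent field lines drag the viscous fluid. For a high Fourier mode $k$, the rate of this damping is about $(\omega\cdot k)^2/(\nu|k|^2)$, so that the stability problem contains small divisors. They are usually controlled by assuming that $\omega$ is \emph{Diophantine}: for some $c,\tau>0$,
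\begin{equation}\label{dio}
|\omega\cdot k|\ge c\,|k|^{-\tau},\qquad k\in\Z^d\setminus\{0\}.
\end{equation}
Our goal is to decide whether \eqref{dio} can be removed. We will show that it can for $d=2$ and that it cannot for $d\ge3$. We will also show that the obstruction for $d\ge 3$ lies in the topology of the field lines.

\subsection{Some remarks on the literature}
In the whole space, global solutions near a constant field were constructed in \cite{LXZ15,RWXZ14,Zh14} for $d=2$, and in \cite{XZ15,AZ17} for $d=3$. Strips and slabs are treated in \cite{RXZ16,TW18}. These works exploit the spreading of the solution over a continuum of frequencies, or the boundary conditions. Neither is available on $\T^d$.

The results on the torus that we know are of two kinds.
\begin{enumerate}
\item The field is parallel to a coordinate axis, and parity conditions on the data eliminate the undamped modes. This is the setting of Pan, Zhou and Zhu \cite{PZZ18}.
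\item The field is Diophantine and no symmetry is imposed. This is the setting of Chen, Zhang and Zhou \cite{CZZ22}, who treat $d=3$. The regularity and the decay rates were improved by Xie, Jiu and Liu \cite{XJL24}, who include $d=2$. See \cite{WZ23} for compressible fluids.
\end{enumerate}
In the second group, the number of derivatives grows with $\tau$, and the size of the perturbation depends on $c$ and $\tau$. To our knowledge, stability without symmetry was undecided for Liouville vectors in every dimension, and it was not known whether \eqref{dio} is necessary.

Our stability theorem needs $m>d/2+2$ derivatives, whatever $\omega$ is, and its constants do not depend on the direction of $\omega$. On the other hand, it gives no rate of decay, while \cite{CZZ22,XJL24} do.

\subsection{The method in the present paper}
We take the main idea from Wang and de la Llave \cite{WL19}, who built on \cite{CCL13} to construct response solutions of strongly damped oscillators for all forcing frequencies. They replace $\omega\cdot k$ by a real variable $a$ and use the damping to bound the Fourier multipliers uniformly in $a$. These bounds pass to the nonlinear problem in Banach algebras whose norms are computed from the Fourier coefficients. At low regularity, they interpolate between convergence in a weak norm and boundedness in a strong one.

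We will see that each Fourier mode of the displacement of the field lines is an oscillator with damping $\nu|k|^2$ and stiffness $a^2$, where $a=\omega\cdot k$. In contrast with \cite{WL19}, the stiffness degenerates, and there is no uniform decay. What remains uniform in $a$ is the \emph{time integral} of the velocity of the oscillator. Summing over $k$, we obtain a time-integrable bound for the velocity across the field lines. The transport terms lose a derivative, so we combine this bound with an energy estimate instead of applying the contraction principle.

Other ingredients have precedents too. Transported potentials and bounds which are integrable in time are used in the plane in \cite{LXZ15,Zh14}. The cubic correction of our energy is a normal form in the sense of \cite{Sh85}. Our unstable solutions form a current sheet on a resonant surface, a mechanism which goes back to Grad \cite{Gr67}. An ansatz like ours, with a shear and a passive third component, was used by Beekie, Friedlander and Vicol \cite{BFV22} for Moffatt's relaxation equation. The additional point here is to carry it out for \eqref{mhd} near every non-Diophantine field, including those with no exact resonance.

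\subsection{Some questions left open}
For $d\ge3$ and $\omega$ not Diophantine, we do not decide whether \emph{all} small perturbations remain smooth. Our unstable solutions do. For $\omega=(0,0,1)$, this question contains the global regularity problem for small solutions of the planar system without background field. We have not tried to optimize the number of derivatives.

\subsection{Organization of this paper}
In Section~\ref{sec:form} we reduce \eqref{mhd} to a system of oscillators. Section~\ref{sec:spaces} introduces the norms, and Section~\ref{sec:main} contains the statements. Stability is proved in Section~\ref{sec:stab} and instability in Section~\ref{sec:inst}. In Section~\ref{sec:cor} we deduce the classification of the stable fields.

\section{The formulation for equation \eqref{mhd}}\label{sec:form}

\subsection{Preliminaries}
The averages of $u$ and $B$ are conserved. By Galilean invariance, we assume that $u$ has average zero, and we denote by $\omega$ the average of $B$. After rescaling time, the fields and $\nu$, we may assume $|\omega|=1$. We write
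\[
\dw=\omega\cdot\nabla,\qquad \Pi=I-\omega\otimes\omega,\qquad v=\Pi u,\qquad a_k=\omega\cdot k .
\]

All the data will be $C^\infty$. We use the classical local theory, obtained by the energy method as in \cite[Chapter 2]{Ma84}: smooth data give a unique smooth solution on a maximal interval $[0,T_*)$, and $T_*=\infty$ if $(u,B)$ remains bounded in $H^m$ for some $m>d/2+1$.

\subsection{Deformations of the constant field}
For $\varphi:\T^d\to\R^d$ we define
\[
\mathcal B[\varphi]=\adj(I+\nabla\varphi)\,\omega ,
\]
where $\nabla\varphi$ is the Jacobian matrix and $\adj$ is the adjugate. If $\Psi=\mathrm{id}+\varphi$ is a diffeomorphism, then $\mathcal B[\varphi]=\det(\nabla\Psi)(\nabla\Psi)^{-1}\omega$. Thus $\Psi$ maps the field lines of $\mathcal B[\varphi]$ to those of $\omega$. We do not require that $\Psi$ preserve volume.

Take orthonormal coordinates $(x',x_d)$ in which $\omega$ is the last basis vector, and put $\alpha_i=x_i+\varphi_i$. The flux form of $\mathcal B[\varphi]$ is $\pm\, d\alpha_1\wedge\dots\wedge d\alpha_{d-1}$. Hence $\mathcal B[\varphi]$ is divergence free, has average $\omega$, and depends only on $\psi=\Pi\varphi$. With $J=I+\nabla'\psi$, a square matrix of order $d-1$, we have
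\begin{equation}\label{Bpsi}
\mathcal B[\psi]=h+\beta\omega,\qquad \beta=\det J,\qquad h=-\adj(J)\,\dw\psi\in\omega^\perp .
\end{equation}
For $d=2$ this reads $\mathcal B[\psi]=(-\partial_2\psi,1+\partial_1\psi)$, so that $\psi$ is a stream function. In particular, \emph{every} planar divergence-free field with average $\omega$ has the form \eqref{Bpsi}.

Let $(u,B)$ be a smooth solution with $B(0)=\mathcal B[\psi_0]$, where $\psi_0$ takes values in $\omega^\perp$ and has average zero. Define $\psi$ by
\begin{equation}\label{psi}
\psi_t+v=g:=-u\cdot\nabla\psi,\qquad \psi(0)=\psi_0 .
\end{equation}
Then $\psi$ is smooth, takes values in $\omega^\perp$ and has average zero. Equation \eqref{psi} says that $\alpha_1,\dots,\alpha_{d-1}$ are transported by $u$. So is the flux form, which means that $\mathcal B[\psi]$ solves the second equation in \eqref{mhd}. By uniqueness for this linear equation, $B=\mathcal B[\psi]$ on $[0,T_*)$.

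\subsection{Reduction to damped oscillators}
We introduce
\begin{equation}\label{RZS}
R=\beta h+\dw\psi,\qquad Z=\beta^2-1-2\dv\psi,\qquad S=h\otimes h-u\otimes u .
\end{equation}
By \eqref{Bpsi}, $R=P(\nabla\psi)\dw\psi$, where $P$ is a matrix polynomial with $P(0)=0$. Also, $Z$ is a polynomial in $\nabla\psi$ without constant or linear terms.

The components of $B\cdot\nabla B$ across and along $\omega$ are $\dw(\beta h)+\dv(h\otimes h)$ and $\dw(\beta^2)+\dv(\beta h)$. Therefore
\begin{equation}\label{lor}
B\cdot\nabla B=\dw\big(\omega\dv\psi-\dw\psi\big)+\dw R+(\dw Z+\dv R)\,\omega+\dv(h\otimes h).
\end{equation}
The first term on the right is divergence free. Let $\mathbb P$ be the Leray projector and set
\[
f=\Pi\,\mathbb P\big[\dw R+(\dw Z+\dv R)\,\omega+\dv S\big].
\]
Applying $\Pi\mathbb P$ to the first equation in \eqref{mhd} and using \eqref{psi}, we obtain, for $k\ne0$,
\begin{equation}\label{osc}
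\hat v_k'=-\nu|k|^2\hat v_k+a_k^2\hat\psi_k+\hat f_k,\qquad \hat\psi_k'=-\hat v_k+\hat g_k .
\end{equation}
The symbol of $\Pi\mathbb P$ has norm at most $1$. It maps $\omega$ to $-a_k|k|^{-2}\Pi k$, whose length is at most $|a_k|/|k|$. Hence
\begin{equation}\label{fk}
|\hat f_k|\le 2|a_k||\hat R_k|+\frac{a_k^2}{|k|}|\hat Z_k|+|k||\hat S_k| .
\end{equation}

\subsection{Some heuristic considerations}
Drop $f$ and $g$ in \eqref{osc}. When $a_k$ is small, $\hat\psi_k$ relaxes at the rate $r_k\approx a_k^2/(\nu|k|^2)$, and $\hat v_k\approx r_k\hat\psi_k$. The small divisor lengthens the relaxation and reduces the velocity by the same factor, so that it cancels in $\int|\hat v_k|\,dt$. There is no such cancellation for the velocity along $\omega$, which will only be square integrable in time. This is sufficient, because in $u\cdot\nabla\psi$ that component multiplies $\dw\psi$, which is also square integrable.

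\section{Function spaces}\label{sec:spaces}

For $s\in\R$ and $\langle k\rangle=\max(1,|k|)$, we use the Sobolev and Wiener norms
\[
\|\phi\|_s^2=\sum_{k\in\Z^d}\langle k\rangle^{2s}|\hat\phi_k|^2,\qquad |\phi|_s=\sum_{k\in\Z^d}\langle k\rangle^{s}|\hat\phi_k| .
\]
The following properties are standard consequences of the inequalities of Cauchy--Schwarz, Young and Peetre.

\begin{lemma}\label{spaces}
\begin{enumerate}
\item If $r>s+d/2$, then $|\phi|_s\le C\|\phi\|_r$.
\item If $s>d/2$, then $\|\phi\chi\|_s\le C\|\phi\|_s\|\chi\|_s$.
\item For every $s\in\R$, $|\phi\chi|_s\le C|\phi|_{|s|}\,|\chi|_s$.
\item For nonnegative sequences, $\sum_{p,q}x_py_qz_{p+q}\le\|x\|_{\ell^1}\|y\|_{\ell^2}\|z\|_{\ell^2}$.
\end{enumerate}
\end{lemma}

\section{Statement of the main results}\label{sec:main}

Recall that $|\omega|=1$, that $\nu>0$ is arbitrary, and that $u_0$ is always divergence free with average zero.

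\begin{theorem}\label{thm:main}
Let $d\ge2$ and $m>d/2+2$. There are $\delta_0,C>0$, depending only on $d,m,\nu$, with the following property. Let $\omega$ be any unit vector. Let $u_0$ and $\psi_0:\T^d\to\omega^\perp$ be smooth, with average zero, and assume
\[
E_0:=\|u_0\|_m+\|\psi_0\|_{m+1}\le\delta_0 .
\]
Then the solution of \eqref{mhd} with data $(u_0,\mathcal B[\psi_0])$ is global and smooth, and
\begin{equation}\label{bound}
\sup_{t\ge0}\big(\|u\|_m+\|B-\omega\|_m\big)+\int_0^\infty|\Pi u|_2\,dt\le CE_0 .
\end{equation}
As $t\to\infty$, $u\to0$ in $H^m$ and $B\to\beta_\infty\omega$ in $H^s$ for all $s<m$, where $\beta_\infty$ is a scalar function with $\dw\beta_\infty=0$. If $\omega\cdot k\ne0$ for all $k\in\Z^d\setminus\{0\}$, then $\beta_\infty=1$.
\end{theorem}

In the plane, the assumption on the form of the initial field is no restriction.

\begin{theorem}\label{thm:2d}
Let $d=2$ and $m>3$. For every unit vector $\omega$, the conclusions of Theorem~\ref{thm:main} hold for all smooth divergence-free data $(u_0,\omega+b_0)$ such that $b_0$ has average zero and $E_0:=\|u_0\|_m+\|b_0\|_m\le\delta_0$.
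\end{theorem}

In higher dimension, that assumption cannot be dropped.

\begin{theorem}\label{thm:inst}
Let $d\ge3$ and suppose that $\omega$ is not Diophantine. For all $m\ge1$ and $\varepsilon,K>0$, there is a global smooth solution of \eqref{mhd}, with $B$ of average $\omega$, such that
\[
u(0)=0,\qquad \|B(0)-\omega\|_m\le\varepsilon,\qquad \sup_{t\ge0}\|B(t)-\omega\|_1>K .
\]
\end{theorem}

To summarize these results, we use a notion of stability which tolerates any finite loss of derivatives.

\begin{definition}
The field $\omega$ is \emph{stable} if there is $m\ge 1$ such that, for every $\eta>0$, the following holds for some $\delta>0$. All smooth divergence-free data $(u_0,\omega+b_0)$, with $u_0,b_0$ of average zero and $\|u_0\|_m+\|b_0\|_m\le\delta$, give global smooth solutions with $\sup_{t\ge0}(\|u\|_1+\|B-\omega\|_1)\le\eta$.
\end{definition}

\begin{corollary}\label{cor}
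For $d=2$, every nonzero constant field is stable. For $d\ge3$, a nonzero constant field is stable if and only if it is Diophantine.
\end{corollary}

\begin{remark}
For $d=3$, the sufficiency of \eqref{dio} is due to \cite{CZZ22}. We will recover it from Theorem~\ref{thm:main} and a theorem of Moser. In that argument, the only role of \eqref{dio} is to straighten the initial field lines.
\end{remark}

\section{Stability: Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:2d}}\label{sec:stab}

In this section, $C$ and $c$ denote positive constants depending only on $d,m,\nu$. We consider the solution on $[0,T_*)$, with $\psi$ given by \eqref{psi}, and we put
\begin{equation*}
E=\|u\|_m+\|\psi\|_{m+1},\qquad D=\|u\|_{m+1}+\|\dw\psi\|_m,\qquad W=|v|_2+|\dw^2\psi|_0 .
\end{equation*}
Since $m>d/2+2$, Lemma~\ref{spaces} gives
\begin{equation}\label{emb}
|u|_2+|\psi|_3\le CE,\qquad |u|_2+|\dw\psi|_2\le CD .
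\end{equation}

\subsection{Estimates on the multipliers}
We study \eqref{osc} with $a_k$ replaced by a real variable. Note that $\mu=\nu|k|^2$ and $a=a_k$ satisfy $|a|\le\mu/\nu$ for all $k\ne0$.

\begin{lemma}\label{mult}
Let $\mu>0$, and let $a$ be any real number with $|a|\le\mu/\nu$. Suppose that $V,Y,F,G:[0,T]\to\mathbb C^d$ satisfy
\[
V'=-\mu V+a^2Y+F,\qquad Y'=-V+G .
\]
Then $e=|\mu Y-V|^2+|V|^2+2a^2|Y|^2$ is comparable to $|V|^2+\mu^2|Y|^2$, and
\begin{equation}\label{eid}
\begin{split}
\tfrac12e'+\mu\big(|V|^2+a^2|Y|^2\big)
=\re\big[&\mu^2G\cdot\bar Y-\mu F\cdot\bar Y\\
&-\mu G\cdot\bar V+2F\cdot\bar V+2a^2G\cdot\bar Y\big].
\end{split}
\end{equation}
Moreover,
\begin{equation}\label{L1}
\int_0^T\big(\mu|V|+a^2|Y|\big)dt\le C\Big(|V(0)|+\mu|Y(0)|+\int_0^T\big(|F|+\mu|G|\big)dt\Big).
\end{equation}
The constants depend only on $\nu$.
\end{lemma}

\begin{proof}
The comparison follows from $|a|\le\mu/\nu$. The identity \eqref{eid} is a direct computation, in which we use $(\mu Y-V)'=-a^2Y+\mu G-F$.

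By Duhamel's formula and Fubini's theorem, it is enough to prove \eqref{L1} for $F=G=0$. Since $\mu\ge\nu^2a^2/\mu$, \eqref{eid} then gives $e'\le-2c\,(a^2/\mu)\,e$. Hence
\[
a^2|Y(t)|\le C\,\frac{a^2}{\mu}\exp\Big(-c\,\frac{a^2}{\mu}\,t\Big)\,e(0)^{1/2}.
\]
The integral of the right side over $[0,\infty)$ is at most $Ce(0)^{1/2}$ for every $a$, including $a=0$. Finally, the equation for $V$ yields $\int_0^T\mu|V|\le|V(0)|+\int_0^Ta^2|Y|$.
\end{proof}

\subsection{Estimates on the nonlinear terms}

\begin{lemma}\label{nonlin}
If $E\le1$, then
\begin{gather}
\|R\|_m+\|\dw Z\|_{m-1}+\|S\|_m+\|f\|_{m-1}+\|g\|_m\le CED,\label{n1}\\
\|S\|_m\le CD^2,\qquad \|B\cdot\nabla B\|_{m-1}\le C\|\dw\psi\|_m,\label{n2}\\
|f|_0+|g|_2\le C(EW+D^2).\label{n3}
\end{gather}
\end{lemma}

\begin{proof}
The spaces $H^m$ and $H^{m-1}$ are algebras. By \eqref{Bpsi} and the structure of $R$ and $Z$,
\[
\|h\|_m\le C\|\dw\psi\|_m,\qquad \|R\|_m+\|\dw Z\|_{m-1}\le CE\,\|\dw\psi\|_m .
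\]
Both $\|u\|_m$ and $\|\dw\psi\|_m$ are at most $\min(E,D)$. This gives the bounds for $S$ and $g$ in \eqref{n1} and \eqref{n2}. The bound for $f$ follows from \eqref{fk}, and the bound for $B\cdot\nabla B$ from \eqref{lor}.

We turn to \eqref{n3}. Since $g=-v\cdot\nabla\psi-(\omega\cdot u)\dw\psi$, Lemma~\ref{spaces}(3) and \eqref{emb} give
\[
|g|_2\le C\big(|v|_2|\psi|_3+|u|_2|\dw\psi|_2\big)\le C(EW+D^2).
\]
By \eqref{fk}, $|f|_0\le2|\dw R|_0+|\dw^2Z|_{-1}+|S|_1$, and $|S|_1\le C\|S\|_m\le CD^2$.

Expand $\dw R$ and $\dw^2Z$ by the Leibniz rule. Each monomial contains $\dw$ twice. If the two derivatives fall on different factors, the norm $|\cdot|_0$ of the monomial is at most $C|\dw\psi|_1^2\le CD^2$. The remaining terms are $P(\nabla\psi)\dw^2\psi$ in $\dw R$ and $\tilde P(\nabla\psi)\nabla\dw^2\psi$ in $\dw^2Z$, where $\tilde P$ is a polynomial with $\tilde P(0)=0$. By Lemma~\ref{spaces}(3),
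\[
|P\,\dw^2\psi|_0+|\tilde P\,\nabla\dw^2\psi|_{-1}\le C\big(|P|_0+|\tilde P|_1\big)|\dw^2\psi|_0\le CEW.\qedhere
\]
\end{proof}

\begin{proposition}\label{propW}
There is $\delta_1>0$, depending only on $d,m,\nu$, such that if $E\le\delta_1$ on $[0,T]$, then
\[
\int_0^TW\,dt\le C\Big(E_0+\int_0^TD^2dt\Big).
\]
\end{proposition}

\begin{proof}
Apply \eqref{L1} to \eqref{osc} and sum over $k\neq0$. By \eqref{emb} and \eqref{n3},
\[
\int_0^TW\le CE_0+C\int_0^T\big(|f|_0+|g|_2\big)\le CE_0+C\delta_1\int_0^TW+C\int_0^TD^2 .
\]
The integral of $W$ is finite because the solution is smooth. For small $\delta_1$ it can be absorbed in the left side.
\end{proof}

\subsection{The energy estimate}

\begin{proposition}\label{propE}
There is a functional $\mathcal E$ of $(u,\psi)$ such that, after decreasing $\delta_1$, and as long as $E\le\delta_1$,
\[
cE^2\le\mathcal E\le CE^2,\qquad \mathcal E'+cD^2\le CWE^2 .
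\]
\end{proposition}

\begin{proof}
\textbf{Step 1. The quadratic energy.} Let $e_k$ be the quantity $e$ of Lemma~\ref{mult} for the system \eqref{osc}, and let
\[
\mathcal E_1=\tfrac12\sum_{k\ne0}|k|^{2m-2}e_k .
\]
It is comparable to $\|\psi\|_{m+1}^2+\|v\|_{m-1}^2$. We multiply \eqref{eid} by $|k|^{2m-2}$ and sum.

By \eqref{n1}, the last three terms on the right contribute at most
\[
C\big(\|g\|_m\|v\|_m+\|f\|_{m-1}\|v\|_{m-1}+\|g\|_m\|\dw\psi\|_m\big)\le CED^2 .
\]
For the second term we use \eqref{fk}, and we move one factor $a_k$ onto $\hat\psi_k$ in the terms with $R$ and $Z$:
\[
\sum_k|k|^{2m}|\hat f_k||\hat\psi_k|\le\big(2\|R\|_m+\|\dw Z\|_{m-1}\big)\|\dw\psi\|_m+\|S\|_m\|\psi\|_{m+1}\le CED^2 .
\]
Therefore
\begin{equation}\label{E1}
\mathcal E_1'+\nu\|\dw\psi\|_m^2\le-\nu^2I+CED^2,\qquad I=\re\sum_k|k|^{2m+2}\,\widehat{(u\cdot\nabla\psi)}_k\cdot\overline{\hat\psi_k}.
\end{equation}

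\textbf{Step 2. The transport term.} Let $\chi=(-\Delta)^{(m+1)/2}\psi$. Since $\dv u=0$, we have $\int(u\cdot\nabla\chi)\cdot\chi\,dx=0$. Subtracting this from $I$, we get
\[
I=\re\sum_{p+q=k}\mathrm i\,(\hat u_p\cdot q)\big(|k|^{m+1}-|q|^{m+1}\big)|k|^{m+1}\,\hat\psi_q\cdot\overline{\hat\psi_k},
\]
where $p,q,k$ are all nonzero. We will use
\[
\hat u_p\cdot q=\hat v_p\cdot q+(\omega\cdot\hat u_p)\,a_q,\qquad \big||k|^{m+1}-|q|^{m+1}\big|\le C|p|\big(|p|^m+|q|^m\big).
\]
By Lemma~\ref{spaces}(4), the terms with $(\omega\cdot\hat u_p)a_q$ contribute at most
\[
C\big(|u|_1\|\dw\psi\|_m+\|u\|_{m+1}|\dw\psi|_0\big)\|\psi\|_{m+1}\le CED^2 .
\]
The terms with $\hat v_p\cdot q$ and $|p|\le|q|$ contribute at most $C|v|_1\|\psi\|_{m+1}^2\le CWE^2$. What remains is $\mathcal C(v,\psi,\psi)$, where
\[
\mathcal C(z,\phi,\tilde\phi)=\re\sum_{\substack{p+q=k\\|p|>|q|}}\mathrm i\,(\hat z_p\cdot q)\big(|k|^{m+1}-|q|^{m+1}\big)|k|^{m+1}\,\hat\phi_q\cdot\overline{\hat{\tilde\phi}_k}.
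\]

\textbf{Step 3. The cubic correction.} In the last sum $|k|\le2|p|$, and each term is bounded by
\begin{equation}\label{term}
C\,|p|^{m+1}|\hat z_p|\cdot|q||\hat\phi_q|\cdot|k|^{m+1}|\hat{\tilde\phi}_k| .
\end{equation}
Consequently, for $j=0,1$,
\begin{equation}\label{C1}
|\mathcal C(z,\phi,\tilde\phi)|\le C\|z\|_{m+1+j}\,|\phi|_1\,\|\tilde\phi\|_{m+1-j}.
\end{equation}
Since $a_p=a_k-a_q$, we also have in this sum
\begin{equation}\label{angle}
\frac{|a_p|}{|p|}\le2\frac{|a_k|}{|k|}+\frac{|a_q|}{|q|}.
\end{equation}

Now take $z=(-\nu\Delta)^{-1}v$. By \eqref{osc} we can write $v=-z_t+y$, where $\hat y_p=(a_p^2\hat\psi_p+\hat f_p)/(\nu|p|^2)$. By \eqref{fk},
\[
|p|^{m+1}|\hat y_p|\le C\,\frac{|a_p|}{|p|}\,\zeta_p+C|p|^m|\hat S_p|,\qquad
\zeta_p=|p|^m\big(|a_p\hat\psi_p|+|\hat R_p|\big)+|p|^{m-1}|a_p\hat Z_p| .
\]
Lemma~\ref{nonlin} gives $\|\zeta\|_{\ell^2}\le CD$. Using \eqref{term}, \eqref{angle} and Lemma~\ref{spaces}(4), we obtain
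\[
|\mathcal C(y,\psi,\psi)|\le CD\big(|\psi|_1\|\dw\psi\|_m+|\dw\psi|_0\|\psi\|_{m+1}\big)+C\|S\|_mE^2\le CED^2 .
\]
Next,
\[
\mathcal C(z_t,\psi,\psi)=\frac d{dt}\mathcal C(z,\psi,\psi)-\mathcal C(z,\psi_t,\psi)-\mathcal C(z,\psi,\psi_t).
\]
We have $\|z\|_{m+2}\le C\min(E,D)$. By \eqref{psi} and \eqref{n1}, $|\psi_t|_1\le C\|\psi_t\|_m\le CD$. So \eqref{C1}, with $j=0$ and $j=1$ respectively, bounds the last two terms by $CED^2$. It also gives $|\mathcal C(z,\psi,\psi)|\le CE^3$. Altogether, \eqref{E1} becomes
\begin{equation}\label{E2}
\frac d{dt}\big(\mathcal E_1-\nu^2\mathcal C(z,\psi,\psi)\big)+\nu\|\dw\psi\|_m^2\le CED^2+CWE^2 .
\end{equation}

\textbf{Step 4. The full velocity.} Take the $H^m$ product of the first equation in \eqref{mhd} with $u$. By \eqref{n2} and $\|u\cdot\nabla u\|_{m-1}\le C\|u\|_m^2\le CED$,
\begin{equation}\label{Eu}
\frac d{dt}\|u\|_m^2+\nu\|u\|_{m+1}^2\le C_2\|\dw\psi\|_m^2+CE^2D^2 ,
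\end{equation}
with $C_2=C_2(d,m,\nu)$. We define
\[
\mathcal E=\mathcal E_1-\nu^2\mathcal C(z,\psi,\psi)+\frac{\nu}{2C_2}\|u\|_m^2 .
\]
For small $E$, it is comparable to $E^2$. By \eqref{E2} and \eqref{Eu}, $\mathcal E'+2cD^2\le CED^2+CWE^2$. The term $CED^2$ is absorbed when $\delta_1$ is small.
\end{proof}

\subsection{Existence and convergence of the solutions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $T<T_*$, let $X(T)^2=\sup_{[0,T]}E^2+\int_0^TD^2dt$. This is a continuous function with $X(0)=E_0$. As long as $X\le\delta_1$, Propositions~\ref{propW} and~\ref{propE} give
\[
X^2\le CE_0^2+CX^2\int_0^TW\,dt\le CE_0^2+CX^2\big(E_0+X^2\big).
\]
Decreasing $\delta_1$ once more, we deduce $X\le C_1E_0$ for some $C_1\ge1$. Take $\delta_0=\delta_1/(2C_1)$. By continuity, $X\le C_1E_0$ on all of $[0,T_*)$. Since $\|B-\omega\|_m\le C\|\psi\|_{m+1}$, we conclude that $T_*=\infty$. Proposition~\ref{propW} completes the proof of \eqref{bound}.

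By \eqref{psi} and \eqref{n3}, $|\psi_t|_2\le C(W+D^2)$ is integrable on $[0,\infty)$. So $\psi$ has a limit $\psi_\infty$ in the norm $|\cdot|_2$. Since $\psi$ is bounded in $H^{m+1}$, interpolation gives convergence in $H^{s+1}$ for every $s<m$. Since $\|\dw\psi\|_m^2$ is integrable, $\dw\psi_\infty=0$. By \eqref{Bpsi}, $B$ converges in $H^s$ to $\beta_\infty\omega$, where $\beta_\infty=\det(I+\nabla'\psi_\infty)$ satisfies $\dw\beta_\infty=0$. If $a_k\ne0$ for all $k\neq0$, then $\psi_\infty=0$ and $\beta_\infty=1$.

Finally, $\|u\|_m^2$ is integrable, and by \eqref{Eu} its derivative is bounded above by an integrable function. Hence it tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
In the coordinates of Section~\ref{sec:form}, $b_0=(-\partial_2\psi_0,\partial_1\psi_0)$ for a smooth periodic function $\psi_0$ with average zero, and $\|\psi_0\|_{m+1}=\|b_0\|_m$. Thus $\omega+b_0=\mathcal B[\psi_0]$, and Theorem~\ref{thm:main} applies.
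\end{proof}

\section{Instability: Proof of Theorem~\ref{thm:inst}}\label{sec:inst}

We use two wave vectors. The first one, $k$, is almost orthogonal to $\omega$ and carries a shear which lasts a very long time. The shear makes the second one, $l$, resonant on a surface. On that surface the mode $l$ is frozen, while next to it the mode is damped.

In this section, $C$ depends only on $d,\nu,K$.

\subsection{Choice of the wave vectors}
Since $\omega$ is not Diophantine, for every $n$ there are arbitrarily long $k\in\Z^d$ with $|\omega\cdot k|\le|k|^{-n}$. (If $\omega$ has an exact resonance, take its multiples.) We can therefore choose $k$, with $N=|k|$ as large as we wish, so that
\begin{equation}\label{small}
a=\omega\cdot k\quad\text{satisfies}\quad |a|\le M^{-200},\qquad M:=N^{(m+2)^2}.
\end{equation}
Put $\delta=N^{-m-1}$ and $Q=\lceil4N/\delta\rceil$.

Since $d\ge3$, there is a two-dimensional coordinate plane which does not contain $k$. Consider the $(Q+1)^2$ integer points of this plane with coordinates in $[0,Q]$. Their products with $\omega$ lie in an interval of length $\sqrt2\,Q$. By the pigeonhole principle, the plane contains an integer vector $l\ne0$ with $|l|\le\sqrt2\,Q$ and $|\omega\cdot l|\le2/Q$. The vectors $k$ and $l$ are linearly independent.

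Let $e'$ be the unit vector in their span with $e'\cdot k=0$ and $\kappa:=e'\cdot l>0$. Let $e''$ be a unit vector orthogonal to $k$ and $l$. The area of the parallelogram spanned by $k$ and $l$ is at least $1$, so $\kappa\ge1/N$. With $\gamma=N^{-1}|l|^{-m}$, we have, for large $N$,
\begin{equation}\label{par}
|\omega\cdot l|\le\tfrac12\kappa\delta,\qquad N,\ |l|,\ \kappa,\ \gamma^{-1},\ (\kappa\delta)^{-1}\le M .
\end{equation}

\subsection{A family of exact solutions}
Write $\xi=k\cdot x$ and $\eta=l\cdot x$. We look for a solution with $p=0$ of the form
\begin{align*}
u&=y_1(t)\cos\xi\;e'+\re\big(w(t,\xi)e^{\mathrm i\eta}\big)e'',\\
B&=\omega+y_2(t)\sin\xi\;e'+\re\big(\sigma(t,\xi)e^{\mathrm i\eta}\big)e'',
\end{align*}
where $w$ and $\sigma$ are complex valued and $2\pi$-periodic in $\xi$. These fields are divergence free, with averages $0$ and $\omega$. On functions of $(\xi,\eta)$ we have $e'\cdot\nabla=\kappa\partial_\eta$ and $e''\cdot\nabla=0$. So \eqref{mhd} reduces to
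\begin{gather}
y_1'=-\nu N^2y_1+ay_2,\qquad y_2'=-ay_1,\label{yy}\\
w_t+\mathrm i\kappa y_1\cos\xi\;w+\nu\Lambda w=\mathcal D\sigma,\qquad
\sigma_t+\mathrm i\kappa y_1\cos\xi\;\sigma=\mathcal Dw,\label{ws}
\end{gather}
where
\[
\mathcal D=a\partial_\xi+\mathrm i\,(\omega\cdot l+\kappa y_2\sin\xi),\qquad \Lambda e^{\mathrm ij\xi}=|jk+l|^2e^{\mathrm ij\xi}.
\]
We take the initial values
\[
y_1=0,\qquad y_2=\delta,\qquad w=0,\qquad \sigma=\gamma .
\]
Then $u(0)=0$ and $\|B(0)-\omega\|_m\le2/N\le\varepsilon$ for large $N$.

The system \eqref{yy} is linear. Once it is solved, \eqref{ws} is linear with smooth coefficients, $\mathcal D$ is skew-adjoint, and $\Lambda$ is self-adjoint and commutes with $\partial_\xi$. The usual energy estimates give a global smooth solution.

Since $y_1^2+y_2^2$ does not increase, \eqref{yy} yields
\begin{equation}\label{ybd}
|y_1(t)|\le|a|t,\qquad |y_2(t)-\delta|\le|a|t .
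\end{equation}
Let $\|\cdot\|$ be the $L^2$ norm in $\xi$. We have $\Lambda\ge1$, because $jk+l$ is a nonzero integer vector. The energy identity for \eqref{ws} then gives
\begin{equation}\label{wen}
\|w(t)\|+\|\sigma(t)\|\le C\gamma,\qquad \int_0^\infty\|w\|^2dt\le C\gamma^2 .
\end{equation}

\subsection{Growth of the current}
Suppose that $\|B(t)-\omega\|_1\le K$ for all $t\ge0$. We will reach a contradiction when $N$ is large.

The $e''$ component of $B$ gives $\sum_j|jk+l|^2|\hat\sigma_j|^2\le2K^2$. Since $|j|\le|jk+l|+|l|$ and $|l|\gamma\le1$, we get $\|\partial_\xi\sigma\|\le C$. Hence
\begin{equation}\label{hol}
|\sigma(t,\xi)-\sigma(t,\tilde\xi)|\le C|\xi-\tilde\xi|^{1/2}.
\end{equation}

Let $\lambda(\xi)=\omega\cdot l+\kappa\delta\sin\xi$. By \eqref{par}, it has a zero $\xi_0\in[-\pi/6,\pi/6]$, and
\begin{equation}\label{lam}
\frac{\xi-\xi_0}{2M}\le\lambda(\xi)\le M(\xi-\xi_0)\qquad\text{for }0\le\xi-\xi_0\le\tfrac12 .
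\end{equation}
Fix a smooth function $\rho\ge0$, supported in $[1,2]$, with integral $1$. Put $\rho_r(\xi)=r^{-1}\rho((\xi-\xi_0)/r)$ and $\langle\phi\rangle_r=\int\phi\,\rho_r\,d\xi$. Note that $\|\partial_\xi^j\rho_r\|\le Cr^{-j-1/2}$ for $j=0,1,2$.

We rewrite \eqref{ws} as
\begin{equation}\label{ws2}
\sigma_t=\mathrm i\lambda w+\mathcal R_1,\qquad w_t+\nu\Lambda w=\mathrm i\lambda\sigma+\mathcal R_2 .
\end{equation}
Each term of $\mathcal R_1$ and $\mathcal R_2$ is obtained from $w$ or $\sigma$ by applying $a\partial_\xi$, or by multiplying by $\pm\mathrm i\kappa y_1\cos\xi$ or $\mathrm i\kappa(y_2-\delta)\sin\xi$. Let $T=M^{40}$. For $t\le T$ and $M^{-100}\le r\le M^{-3}$, an integration by parts and \eqref{small}, \eqref{ybd}, \eqref{wen} give
\begin{equation}\label{rem}
|\langle\mathcal R_i\rangle_r|\le C\gamma|a|\big(r^{-3/2}+MTr^{-1/2}\big)\le C\gamma M^{-50},\qquad i=1,2.
\end{equation}

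\textbf{Step 1. The field is frozen near $\xi_0$.} Take $r=M^{-100}$. By \eqref{lam} and \eqref{wen},
\[
|\langle\lambda w\rangle_r|\le C\gamma Mr^{1/2}=C\gamma M^{-49}.
\]
The first equation in \eqref{ws2} and \eqref{rem} give $|\langle\sigma(t)\rangle_r-\gamma|\le C\gamma M^{-9}$ for $t\le T$. By \eqref{hol}, on the interval $[\xi_0,\xi_0+2M^{-3}]$ the function $\sigma(t,\cdot)$ differs from $\langle\sigma(t)\rangle_r$ by at most $CM^{-3/2}\le C\gamma M^{-1/2}$. So, for large $N$,
\begin{equation}\label{pos}
\re\sigma(t,\xi)\ge\gamma/2\qquad\text{for }0\le t\le T,\quad 0\le\xi-\xi_0\le2M^{-3}.
\end{equation}

\textbf{Step 2. The fluid cannot sustain the resulting force.} Take now $r=M^{-3}$. On the support of $\rho_r$ we have $\lambda\ge M^{-4}/2$, by \eqref{lam}. With \eqref{pos}, this gives
\[
\re\int_0^T\langle\lambda\sigma\rangle_r\,dt\ge\tfrac14\gamma M^{36}.
\]
On the other hand, $\|\Lambda\rho_r\|\le CM^2r^{-5/2}$. We integrate the second equation in \eqref{ws2} against $\rho_r$ and over $[0,T]$. By \eqref{wen}, \eqref{rem} and the Cauchy--Schwarz inequality in time,
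\[
\Big|\int_0^T\langle\lambda\sigma\rangle_r\,dt\Big|\le C\gamma\big(r^{-1/2}+T^{1/2}M^2r^{-5/2}+TM^{-50}\big)\le C\gamma M^{30}.
\]
The two bounds are incompatible for large $N$. This proves Theorem~\ref{thm:inst}. \qed

\section{The stable fields: Proof of Corollary~\ref{cor}}\label{sec:cor}

The case $d=2$ follows from Theorem~\ref{thm:2d}. For $d\ge3$, the necessity of \eqref{dio} follows from Theorem~\ref{thm:inst}.

For the sufficiency, we use the normal form theorem of Arnold and Moser for vector fields on the torus \cite{Mo66}; see \cite{Ze75} for the $C^\infty$ theory. It reads as follows.

\emph{Let $\omega$ be Diophantine and $s>0$. There is $m'$ such that, for every $\varepsilon>0$, the following holds for some $\delta>0$. For every smooth vector field $b$ with $\|b\|_{m'}\le\delta$, there are $\lambda\in\R^d$ and a smooth diffeomorphism $\Psi=\mathrm{id}+\varphi$ of $\T^d$ with $\|\varphi\|_s\le\varepsilon$ and}
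\begin{equation}\label{moser}
(\nabla\Psi)(\omega+b+\lambda)=\omega .
\end{equation}

Fix $m>d/2+2$. We apply this theorem with $s=m+1$ to a divergence-free field $b_0$ with average zero, and we may assume $m'\ge m$. Since $\omega+b_0+\lambda$ is divergence free, $(\omega+b_0+\lambda)\cdot\nabla\varphi$ has average zero. Averaging \eqref{moser}, we find $\lambda=0$.

Thus $B_0=\omega+b_0$ equals $(\nabla\Psi)^{-1}\omega$, and $\mathcal B[\varphi]=\det(\nabla\Psi)B_0$. Both $B_0$ and $\mathcal B[\varphi]$ are divergence free, so $\det\nabla\Psi$ is constant along the flow of $B_0$. This flow is conjugate to a linear flow with dense orbits. Hence $\det\nabla\Psi$ is constant, and its value is $1$ because $\Psi$ has degree one.

Therefore $B_0=\mathcal B[\psi_0]$, where $\psi_0$ is $\Pi\varphi$ minus its average, and $\|\psi_0\|_{m+1}\le\varepsilon$. For small $\varepsilon$ and small $\|u_0\|_{m'}$, Theorem~\ref{thm:main} applies, and \eqref{bound} shows that $\omega$ is stable. \qed

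\end{document}
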